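\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Random Cayley hypergraphs and\\ random differences in Szemer\'edi's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every fixed $k$, Szemer\'edi's theorem on $k$-term
progressions in $[n]$ remains true when the common difference is restricted to
a random set of $O(\sqrt{n\log n})$ integers. The best previous bound was
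$n^{1-2/k}$ up to logarithmic factors, which corresponds to the best known
lower bounds for $k$-query locally decodable codes. It follows that a random
sequence of integers with density $s^{-a}$, for any $a<1/2$, is almost surely
good for multiple recurrence and mean convergence of all orders. We also extend
the covering theorem of Alon and Pham to progressions: there is a collection of
$\exp(\tilde O(\sqrt n))$ dense sets such that, for every dense $A\subseteq[n]$,
one of them consists entirely of common differences of $k$-term progressions in
$A$. All of these results come from a single inequality, whose exponent is
optimal among bounds that are polynomial in $k$.
\end{abstract}

\section{Introduction}

For a subset $A$ of $[n]=\{1,\dots,n\}$ and an integer $k\ge2$, let
\[
 D_k(A)=\{s\ge1:\ x,x+s,\dots,x+(k-1)s\in A\text{ for some }x\}
\]
be the set of common differences of $k$-term progressions in $A$. Thus $D_2(A)$
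is the positive part of $A-A$. By the theorem of Szemer\'edi \cite{Sz} and the
averaging argument of Varnavides \cite{V}, if $A$ is dense then so is $D_k(A)$.

Alon and Pham \cite{AP} showed that sumsets and difference sets have small
\emph{covers}. For instance, there is a collection of $\exp(O(\log^2n))$ dense
sets such that the difference set of every dense set contains one of them. A
small cover is useful because a sparse random set meets all of its members, and
hence meets every difference set. In this paper we study the corresponding
question for $D_k(A)$. How sparse can a random set be and still meet $D_k(A)$
for all dense $A$ at once? In all previous bounds the exponent tends to the
trivial one as $k$ grows. We prove a bound whose exponent does not depend on $k$.

Logarithms are natural, and $\tilde O$ suppresses powers of $\log n$. An event
holds \emph{whp} if its probability tends to $1$ as $n\to\infty$.
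\vspace{5pt}

{\noindent\bf Sparse random Cayley hypergraphs.}
Let $S$ contain each element of $\Z_n$ independently with probability $p$. The
random Cayley hypergraph $H_k(n,p)$ has vertex set $\Z_n$, and its edges are the
$k$-element sets $\{x,x+s,\dots,x+(k-1)s\}$ with $s\in S$. For $k=2$ this is a
random Cayley graph. Alon \cite{A13} conjectured that its independence number is
$\tilde O(p^{-1})$ whp, and Alon and Pham \cite{AP} proved the bound
$\tilde O(p^{-3/2})$. Chae and Lee \cite{CL} extended their method to
hypergraphs defined by sums of $k$ elements.

For progressions of length $k\ge3$, the first problem is to decide when the
independence number $\alpha(H_k(n,p))$ is $o(n)$. This is known as Szemer\'edi's
theorem with random differences. The following is the finite form of a
conjecture of Frantzikinakis, Lesigne and Wierdl.

\begin{conj}[\cite{FLW16}]\label{conj:flw}
Fix $k\ge3$. If $pn/\log n\to\infty$, then $\alpha(H_k(n,p))=o(n)$ whp.
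\end{conj}

The first power savings are due to Frantzikinakis, Lesigne and Wierdl
\cite{FLW12,FLW16} and to Christ \cite{Chr}, with exponents that are
exponentially small in $k$. Bri\"et, Dvir and Gopi \cite{BDG} related the problem
to locally decodable codes. This led to the best bounds known, proved by Bri\"et
and Gopi \cite{BG} for even $k$ and by Bri\"et and Castro-Silva \cite{BC} for
odd $k$.

\begin{thm}[\cite{BG,BC}]\label{thm:known}
For $k\ge3$ and $\delta>0$ there is a constant $C$ such that, if $n$ is prime and
$p\ge n^{-2/k}(\log n)^C$, then $\alpha(H_k(n,p))\le\delta n$ whp.
\end{thm}

The exponent $2/k$ is the one in the best known lower bounds on the length of
$k$-query locally decodable codes \cite{KdW,AGKM,BHKL,JM}, and the proofs use the
same matrix methods. Improving that exponent for general codes is a
long-standing problem. Our first result shows that one can go well beyond it for
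arithmetic progressions. Let $r_k(M)$ be the largest size of a subset of $[M]$
with no $k$-term progression.

\begin{thm}\label{thm:ind}
Let $n\ge3$ and $M\ge k\ge3$, and suppose that
\[
 400\,k^3M^{10}\sqrt{\frac{\log n}{n}}\le p\le1.
\]
Let $S$ contain each element of $[n]$ independently with probability $p$. With
probability at least $1-n^{-1/2}$, every $A\subseteq[n]$ with
$|A|\ge\frac{r_k(M)+2}{M}\,n$ contains a $k$-term progression whose common
difference lies in $S$.

In particular, for every $k\ge3$ and $\delta>0$ there is a constant $C$ such that
$\alpha(H_k(n,p))\le\delta n$ whp whenever $p\ge C\sqrt{(\log n)/n}$.
\end{thm}

This improves the exponent in Theorem \ref{thm:known} for every $k\ge5$. It also
shows that above the square root, restricting the differences has little
quantitative effect. For fixed $k$ and $\eta>0$ and $p\ge n^{-1/2+\eta}$, we may
take $M=\lfloor n^{\eta/11}\rfloor$. So every upper bound on $r_k$ carries over,
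with $n$ replaced by a fixed power of $n$ in the density. In the other direction,
$\alpha(H_k(n,p))\ge r_k(\lfloor n/2\rfloor)$ even when $p=1$.
\vspace{5pt}

{\noindent\bf Random sequences in ergodic theory.}
The problem was originally posed for infinite sequences. Let
$1\ge\sigma_1\ge\sigma_2\ge\cdots\ge0$, and let $R$ contain each positive integer
$s$ independently with probability $\sigma_s$. For $\sigma_s=s^{-a}$ with $a>0$
fixed, the bounds above apply only to progressions of length less than $2/a$. We
can treat all lengths simultaneously.

\begin{thm}\label{thm:erg}
Each of the following statements holds almost surely.
\begin{enumerate}
\item[(i)] If $\sigma_s\sqrt{s/\log s}\to\infty$, then every set of integers of
positive upper density contains arbitrarily long arithmetic progressions with
common difference in $R$.
\item[(ii)] If $\sigma_s=s^{-a}$ with $0<a<1/2$, then for every $\ell\ge1$, every
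invertible probability-preserving system $(X,\mu,T)$ and all
$g_1,\dots,g_\ell\in L^\infty(\mu)$,
\[
 \lim_{n\to\infty}\frac1{|R\cap[n]|}\sum_{s\in R\cap[n]}\ \prod_{j=1}^\ell g_j\circ T^{js}
 =\lim_{n\to\infty}\frac1n\sum_{s=1}^n\ \prod_{j=1}^\ell g_j\circ T^{js}
 \quad\text{in }L^2(\mu).
\]
\end{enumerate}
\end{thm}

The limit on the right exists by the theorem of Host and Kra \cite{HK}.
\vspace{5pt}

{\noindent\bf The key result.}
Let $\BB=\BB(k,n)$ be the set of tuples $f=(f_0,\dots,f_{k-1})$ of functions
$f_j:\Z\to\C$ that are bounded by $1$ in absolute value and vanish outside $[n]$.
For $s\in\Z$ put
\[
 \Lambda_s(f)=\frac1n\sum_{x\in\Z}\ \prod_{j=0}^{k-1}f_j(x+js).
\]
Then $|\Lambda_s(f)|\le1$. We write $\Lambda_s(A)$ for
$\Lambda_s(1_A,\dots,1_A)$. The key result says that the functions
$s\mapsto\Lambda_s(f)$ correlate poorly with random signs.

\begin{thm}\label{thm:key}
Let $k\ge2$ and $n\ge3$. Let $S\subset\Z$ be finite, let $(a_s)_{s\in S}$ be real
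numbers, and let $(\eps_s)_{s\in S}$ be independent uniform signs. Then
\[
 \E\max_{f\in\BB}\Big|\sum_{s\in S}\eps_sa_s\Lambda_s(f)\Big|
 \le12\,k^{3/2}(n\log n)^{1/4}\Big(\sum_{s\in S}a_s^2\Big)^{1/2}.
\]
\end{thm}

As $S$ is arbitrary, this gives a cover for the sets $D_k(A)$.

\begin{thm}\label{thm:cover}
For $k\ge3$ and $\delta>0$ there are $c,C>0$ such that the following holds for
all large $n$. There is a collection $\FF$ of subsets of $[n]$, each of size at
least $cn$, with
\[
 |\FF|\le\exp\big(C\sqrt n\,(\log n)^{5/2}\big),
\]
such that $D_k(A)$ contains a member of $\FF$ whenever $A\subseteq[n]$ and
$|A|\ge\delta n$.
\end{thm}

For comparison, one of the two covers in \cite{AP} is obtained by replacing $A$
with a random subset of itself. For $k$-term progressions that subset needs
about $n^{1-1/k}$ elements. Theorem \ref{thm:cover} achieves for every $k$ the
exponent that sampling gives for $k=2$.

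The exponent $1/4$ in Theorem \ref{thm:key} is best possible in the following
sense.

\begin{prop}\label{prop:sharp}
Suppose that Theorem \ref{thm:key} holds for all $k$ and $n$ with
$12k^{3/2}(n\log n)^{1/4}$ replaced by $Ck^Bn^\theta$, where $C,B,\theta$ are
constants. Then $\theta\ge1/4$.
\end{prop}

The proof of Theorem \ref{thm:key} has two ingredients. First, we maximize with a
quadratic penalty. At the maximum, each value of $f$ is a Lipschitz function of a
signed sum over the progressions through that point. Second, the points can be
ordered so that, once a fraction $u$ of them has appeared, the next point is the
last one in a fraction about $u/k^2$ of its progressions. In a uniformly random
order this fraction would be $u^{k-1}$. We can therefore predict each value of
$f$ accurately from noisy copies of the earlier values. So a noisy copy of $f$
carries little information about the signs, although it retains all of the
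correlation with them.

Comparing the information in a short description with the number of signs it
recovers is the method of Katz and Trevisan \cite{KT}. Replacing a function by
its dual function is a familiar step in additive combinatorics; see for example
\cite{PP}. Propagating information outward from a small known region is in the
spirit of spatial coupling in coding theory \cite{KRU}.
\vspace{5pt}

{\noindent\bf Paper organization.}
Section \ref{sec:main} proves Theorems \ref{thm:key} and \ref{thm:cover}. Section
\ref{sec:app} deduces Theorems \ref{thm:ind} and \ref{thm:erg}. Section
\ref{sec:sharp} proves Proposition \ref{prop:sharp}, and Section \ref{sec:end}
discusses what remains open.

\section{The main inequality and the covering lemma}\label{sec:main}

\subsection{Preliminaries on mutual information}

We write $D(P\|Q)$ for relative entropy and $I(\,\cdot\,;\,\cdot\,)$ for mutual
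information; see \cite{CT} for their basic properties. We need one standard
consequence.

\begin{lem}\label{lem:info}
Let $\eps=(\eps_s)_{s\in S}$ be independent uniform signs, and let $Y$ be a random
vector with conditional law $P_\eps$ given $\eps$. Put $b_s=\E[\eps_s\mid Y]$.
Let $S_0\subseteq S$, and let $Q_\eps$ be a probability measure that depends only
on the signs $\eps_{S_0}=(\eps_s)_{s\in S_0}$. Then
\[
 \sum_{s\in S\setminus S_0}\E\,b_s^2\le2\,\E\,D(P_\eps\|Q_\eps).
\]
\end{lem}

\begin{proof}
By Pinsker's inequality, a sign with mean $b$ has relative entropy at least
$b^2/2$ with respect to a uniform sign. Hence $\E\,b_s^2\le2I(\eps_s;Y)$. The
signs are independent, so conditioning on other signs does not decrease
$I(\eps_s;Y)$. The chain rule then gives
\[
 \sum_{s\in S\setminus S_0}I(\eps_s;Y)
 \le I(\eps_{S\setminus S_0};Y\mid\eps_{S_0})
 =\E\,D(P_\eps\|\overline P_\eps),
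\]
where $\overline P_\eps$ is the conditional law of $Y$ given $\eps_{S_0}$. Finally,
\[
 \E\,D(P_\eps\|Q_\eps)=\E\,D(P_\eps\|\overline P_\eps)+\E\,D(\overline P_\eps\|Q_\eps)
 \ge\E\,D(P_\eps\|\overline P_\eps).\qedhere
\]
\end{proof}

\subsection{A random ordering}

Let $V=\{0,\dots,k-1\}\times[n]$. We identify a vector $y\in\C^V$ with the tuple
of functions $y_j(x)=y(j,x)$, extended by zero outside $[n]$. The formula for
$\Lambda_s(y)$ makes sense for every such $y$. For $v=(j,x)\in V$ and $s\in\Z$, let
\[
 \pi_{v,s}(y)=\prod_{\substack{0\le i<k\\ i\ne j}}y_i\big(x+(i-j)s\big).
\]
The form $\Lambda_s(y)$ is affine in each coordinate $y(v)$, with coefficient
$\pi_{v,s}(y)/n$. For fixed $v$, the products $\pi_{v,s}$ with different $s$
involve disjoint sets of coordinates.

Choose $\alpha,\beta,\gamma$ independently and uniformly in $\T=\mathbb R/\Z$. For
$v=(j,x)\in V$, let $u_v\in[0,1)$ be the fractional part of
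$\alpha x+\beta j+\gamma$. Define the \emph{time} of $v$ and an arc in $\T$ by
\[
 t_v=\frac{u_v}{k^2+j^2},\qquad
 J_v=\{(2j+z)t_v \bmod 1:\ -1<z<1\}.
\]
Almost surely all times are positive, and we assume this from now on. The arc
$J_v$ has length $2t_v<1$. The strictly convex denominator $k^2+j^2$ is what
allows a middle term of a progression to come last.

\begin{lem}\label{lem:order}
Let $v=(j,x)\in V$.
\begin{enumerate}
\item[(a)] If $\alpha s+\beta\in J_v$, then $\pi_{v,s}(y)$ depends only on
coordinates $y(w)$ with $t_w<t_v$.
\item[(b)] The variable $u_v$ is uniform on $[0,1)$. Conditioned on $u_v$, the
events $\alpha s+\beta\in J_v$, for $s\in\Z$, are pairwise independent and each
has probability $2t_v$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), let $i\ne j$ and $h=i-j$, and suppose that $w=(i,x+hs)\in V$. Write
$\alpha s+\beta\equiv(2j+z)t_v$ with $|z|<1$. Modulo $1$,
\[
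 u_w\equiv u_v+h(\alpha s+\beta)
 \equiv t_v\big(k^2+j^2+2jh+hz\big)
 =t_v\big(k^2+i^2-(h^2-hz)\big).
\]
Since $1\le|h|\le k-1$, we have $0<h^2-hz<k^2$. The real number on the right
therefore lies in $[0,t_v(k^2+i^2))$. The fractional part of a nonnegative number
is at most that number, so $u_w<t_v(k^2+i^2)$. This says that $t_w<t_v$.

For (b), the uniformity of $\gamma$ shows that $u_v$ is uniform and independent of
$(\alpha,\beta)$. The arc $J_v$ is determined by $u_v$. For distinct integers $s$
and $s'$, the pair $(\alpha s+\beta,\alpha s'+\beta)$ is uniform on $\T^2$,
because it is the image of $(\alpha,\beta)$ under a nonsingular integer matrix.
\end{proof}

\subsection{The main inequality}

\begin{proof}[Proof of Theorem \ref{thm:key}]
We may assume that $\sum_sa_s^2=1$. Put
\[
 \lambda=\sqrt k\,(n\log n)^{1/4},\qquad
 L_\eps(g)=\re\sum_{s\in S}\eps_sa_s\Lambda_s(g).
\]
Multiplying $g_0$ by a constant of modulus $1$ shows that the maximum in the
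theorem equals $\max_{g\in\BB}L_\eps(g)$. Our goal is to bound its expectation by
$12k\lambda$.

\vspace{4pt}\noindent{\bf Step 1: A penalized maximum.}
For each $\eps$, fix a maximizer $f=f^\eps\in\BB$ of
\[
 L_\eps(g)-\frac{\lambda}{2n}\sum_{v\in V}|g(v)|^2 .
\]
The penalty lies between $0$ and $k\lambda/2$, so
\begin{equation}\label{eq:penalty}
 \max_{g\in\BB}L_\eps(g)\le L_\eps(f)+k\lambda/2 .
\end{equation}
For $v\in V$ let
\[
 D_v=\sum_{s\in S}\eps_sa_s\pi_{v,s}(f).
\]
Fix all coordinates other than $v$ at their values in $f$. As a function of
$z=g(v)$, the penalized expression is then a constant plus
\[
 \frac1n\Big(\re(D_vz)-\frac\lambda2|z|^2\Big)
 =\frac{|D_v|^2}{2n\lambda}-\frac\lambda{2n}\big|z-\overline{D_v}/\lambda\big|^2 .
\]
Let $\Pi$ be the nearest-point projection from $\C$ onto the closed unit disc,
which is $1$-Lipschitz. By maximality,
\begin{equation}\label{eq:fixed}
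 f(v)=\Pi\big(\overline{D_v}/\lambda\big)\qquad\text{for every }v\in V.
\end{equation}

\vspace{4pt}\noindent{\bf Step 2: A noisy copy.}
Let $Y(v)=f(v)+G_v$. Here the $G_v$ are complex Gaussians with density
$\varphi(z)=\frac k\pi e^{-k|z|^2}$, independent of each other and of $\eps$.
Given $\eps$, the variables $Y(v)$ are independent, have mean $f(v)$, and have
second moment at most $1+1/k$. Each monomial in $\Lambda_s$ involves $k$ distinct
coordinates, and at most $n$ of the monomials are nonzero. Using Cauchy--Schwarz
for the second assertion, we obtain
\begin{equation}\label{eq:moments}
 \E[\Lambda_s(Y)\mid\eps]=\Lambda_s(f),\qquad
 \E|\Lambda_s(Y)|^2\le(1+1/k)^k\le e .
\end{equation}
Put $b_s=\E[\eps_s\mid Y]$. By \eqref{eq:moments} and two further applications of
Cauchy--Schwarz,
\begin{equation}\label{eq:test}
 \E\,L_\eps(f)=\re\sum_{s\in S}a_s\,\E\big[b_s\Lambda_s(Y)\big]
 \le\Big(e\sum_{s\in S}\E\,b_s^2\Big)^{1/2}.
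\end{equation}

\vspace{4pt}\noindent{\bf Step 3: Predicting the next value.}
Let $S_0$ be a uniformly random subset of $S$, and let
$\omega=(\alpha,\beta,\gamma,S_0)$. The four components of $\omega$ are chosen
independently of each other and of $(\eps,Y)$. For $v\in V$ and $y\in\C^V$ define
\[
 S_v=\{s\in S_0:\ \alpha s+\beta\in J_v\},\qquad
 \widehat D_v(y)=\frac1{t_v}\sum_{s\in S_v}\eps_sa_s\pi_{v,s}(y),
\]
and let
\[
 \widehat f_v(y)=\Pi\Big(\overline{\widehat D_v(y)}/\lambda\Big).
\]
By Lemma \ref{lem:order}(a), $\widehat f_v(y)$ depends only on $\omega$, on
$\eps_{S_0}$, and on the coordinates $y(w)$ with $t_w<t_v$. We claim that
\begin{equation}\label{eq:mse}
 \E\big|\widehat f_v(Y)-f(v)\big|^2\le\frac{12k^2\log n}{\lambda^2}.
\end{equation}

Condition on $\eps$ and $u_v$. By Lemma \ref{lem:order}(b), the events $s\in S_v$
are pairwise independent and have probability $t_v$. They are independent of $Y$.
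The products $\pi_{v,s}(Y)$ are independent of one another, since they involve
disjoint coordinates. They have mean $\pi_{v,s}(f)$ and second moment at most $e$.
Hence the variables $1_{s\in S_v}\pi_{v,s}(Y)$ are pairwise independent, with mean
$t_v\pi_{v,s}(f)$ and second moment at most $et_v$. It follows that
$\widehat D_v(Y)$ has mean $D_v$, and that
\[
 \E\big[\,|\widehat D_v(Y)-D_v|^2\bigm|\eps,u_v\big]
 \le\frac e{t_v}\sum_{s\in S}a_s^2\le\frac{6k^2}{u_v}.
\]
Now use \eqref{eq:fixed}, the Lipschitz property of $\Pi$, and the trivial bound
$|\widehat f_v(Y)-f(v)|\le2$. Averaging over $u_v$ gives
\[
 \E\big|\widehat f_v(Y)-f(v)\big|^2
 \le\int_0^1\min\Big(4,\frac{6k^2}{\lambda^2u}\Big)\,du
 \le\frac4n+\frac{6k^2\log n}{\lambda^2}.
\]
Since $\lambda^2\le kn$ and $\log n\ge1$, the first term is at most the second.
This proves \eqref{eq:mse}.

\vspace{4pt}\noindent{\bf Step 4: Bounding the information.}
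Fix $\omega$, and list $V$ in order of increasing time, breaking ties
arbitrarily. As $\widehat f_v(y)$ depends only on earlier coordinates,
\[
 \prod_{v\in V}\varphi\big(y(v)-\widehat f_v(y)\big)
\]
is the density of a probability measure $Q_\eps$ on $\C^V$. This measure depends
on $\eps$ only through $\eps_{S_0}$. The conditional law $P_\eps$ of $Y$ has
density $\prod_v\varphi(y(v)-f(v))$. Given $\eps$, the noise $G_v$ has mean zero
and is independent of $\widehat f_v(Y)$. With expectations conditioned on $\eps$
and $\omega$, we therefore have
\begin{align*}
 D(P_\eps\|Q_\eps)
 &=k\sum_{v\in V}\E\Big[\,|G_v+f(v)-\widehat f_v(Y)|^2-|G_v|^2\Big]\\
 &=k\sum_{v\in V}\E\big|f(v)-\widehat f_v(Y)\big|^2 .
\end{align*}
Apply Lemma \ref{lem:info} and average over $\omega$. The numbers $\E\,b_s^2$ do
not depend on $\omega$, and each $s$ lies outside $S_0$ with probability $1/2$.
By \eqref{eq:mse} and $|V|=kn$,
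\[
 \frac12\sum_{s\in S}\E\,b_s^2
 \le2k\cdot kn\cdot\frac{12k^2\log n}{\lambda^2}=24k^2\lambda^2,
\]
where we used $\lambda^4=k^2n\log n$. Together with \eqref{eq:penalty} and
\eqref{eq:test}, this gives
\[
 \E\max_{g\in\BB}L_\eps(g)\le\Big(\frac12+\sqrt{48e}\Big)k\lambda\le12k\lambda .
 \qedhere
\]
\end{proof}

\subsection{The covering theorem}

We first record a quantitative form of the Varnavides argument.

\begin{lem}\label{lem:var}
Let $M\ge k$ and $n\ge M^2$. If $A\subseteq[n]$ and
$|A|\ge\frac{r_k(M)+2}{M}n$, then $\sum_{s\in[n]}\Lambda_s(A)\ge n/M^5$.
\end{lem}

\begin{proof}
Put $r=r_k(M)$ and $H=\lfloor n/M^2\rfloor\ge n/(2M^2)$. For $h\in[H]$, consider
the progressions $P=\{x+ih:0\le i<M\}$ with $1-(M-1)h\le x\le n$. There are at
most $n+n/M$ of them, and each element of $A$ lies in exactly $M$. As $r\le M$,
\[
 \sum_P\big(|A\cap P|-r\big)\ge(r+2)n-r(n+n/M)\ge n .
\]
So for each $h$, at least $n/M$ of these progressions satisfy $|A\cap P|>r$, and
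hence contain a $k$-term progression of $A$. A given $k$-term progression lies in
at most $\binom M2$ progressions of length $M$, since the positions of its first
two terms determine the longer progression. Thus $A$ contains at least
$2Hn/M^3\ge n^2/M^5$ progressions of length $k$.
\end{proof}

A class $\mathcal H$ of functions $[n]\to[0,1]$ is said to
\emph{$\kappa$-shatter} a set $S\subseteq[n]$ if there are reals $(c_s)_{s\in S}$
such that, for every $\eps\in\{\pm1\}^S$, some $h\in\mathcal H$ satisfies
$\eps_s(h(s)-c_s)\ge\kappa$ for all $s\in S$. We use the following result of Alon,
Ben-David, Cesa-Bianchi and Haussler.

\begin{lem}[{\cite[Lemma 3.5]{ABCH}}]\label{lem:abch}
There is an absolute constant $C$ with the following property. Let $0<\eta<1$ and
$d\ge1$, and suppose that $\mathcal H$ does not $(\eta/4)$-shatter any set of size
greater than $d$. Then there is a collection of at most $\exp(Cd\log^2(2n/\eta))$
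functions such that every $h\in\mathcal H$ is within $\eta$ of one of them at
every point of $[n]$.
\end{lem}

\begin{thm}\label{thm:cover-gen}
There is an absolute constant $C$ such that, for $k\ge2$, $n\ge3$ and
$1/n\le\eta<1$, there is a collection $\FF$ of subsets of $[n]$ with
\[
 \log|\FF|\le Ck^3\eta^{-2}\sqrt n\,(\log n)^{5/2}
\]
and with the following property. For every $A\subseteq[n]$, some $F\in\FF$
satisfies
\[
 \{s\in[n]:\Lambda_s(A)>2\eta\}\subseteq F\subseteq D_k(A).
\]
\end{thm}

\begin{proof}
Let $\mathcal H$ consist of the functions $s\mapsto\Lambda_s(A)$ on $[n]$, for
$A\subseteq[n]$. Suppose that it $(\eta/4)$-shatters $S$. Since
$\E\sum_s\eps_sc_s=0$, Theorem \ref{thm:key} gives
\[
 \frac{\eta|S|}4\le\E\max_{A\subseteq[n]}\sum_{s\in S}\eps_s\Lambda_s(A)
 \le12k^{3/2}(n\log n)^{1/4}|S|^{1/2}.
\]
Hence $|S|\le48^2k^3\eta^{-2}\sqrt{n\log n}$. Apply Lemma \ref{lem:abch}, and let
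$\FF$ consist of the sets $\{s:g(s)>\eta\}$, where $g$ runs over the approximating
functions. If $|g(s)-\Lambda_s(A)|\le\eta$ for all $s$, then $\Lambda_s(A)>2\eta$
implies $g(s)>\eta$, which in turn implies $\Lambda_s(A)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
By Szemer\'edi's theorem, there is $M\ge k$ with $(r_k(M)+2)/M\le\delta$. Put
$\eta=1/(4M^5)$. If $|A|\ge\delta n$, then Lemma \ref{lem:var} and the bound
$\Lambda_s(A)\le1$ show that $\Lambda_s(A)>2\eta$ for at least $2\eta n$ values of
$s$. Take the collection given by Theorem \ref{thm:cover-gen} and discard its
members of size less than $2\eta n$.
\end{proof}

\section{Applications of the main inequality}\label{sec:app}

A union bound over the cover in Theorem \ref{thm:cover} already gives the exponent
$1/2$. Using Theorem \ref{thm:key} directly saves logarithmic factors. It also
shows that a random set of differences gives approximately the right count of
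progressions in all sets at once.

\begin{lem}\label{lem:unif}
Let $k\ge2$ and $n\ge3$. Let $\xi_s\in\{0,1\}$ be independent random variables with
means $p_s$, indexed by a finite set of integers. Put $W=\sum_sp_s$ and
\[
 Z=\max_{f\in\BB(k,n)}\Big|\sum_s(\xi_s-p_s)\Lambda_s(f)\Big| .
\]
Then $\E Z\le17k^{3/2}(n\log n)^{1/4}\sqrt W$ and $\Var Z\le W$.
\end{lem}

\begin{proof}
Let $\xi'$ be an independent copy of $\xi$, and let $\eps$ be an independent family
of uniform signs. By Jensen's inequality and the symmetry of $\xi_s-\xi_s'$,
\[
 \E Z\le\E\max_{f\in\BB}\Big|\sum_s\eps_s(\xi_s-\xi_s')\Lambda_s(f)\Big| .
\]
Apply Theorem \ref{thm:key} with $a_s=\xi_s-\xi_s'$. The first claim follows, as
$\E\sum_sa_s^2\le2W$ and $12\sqrt2<17$. Changing one $\xi_s$ changes $Z$ by at most
$1$, so the Efron--Stein inequality gives $\Var Z\le\sum_sp_s(1-p_s)\le W$.
\end{proof}

\subsection{Independence number of random Cayley hypergraphs}

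\begin{proof}[Proof of Theorem \ref{thm:ind}]
Apply Lemma \ref{lem:unif} with $\xi_s=1_{s\in S}$ for $s\in[n]$, so that $W=pn$.
By Chebyshev's inequality, with probability at least $1-n^{-1/2}$ we have
\[
 Z\le18k^{3/2}(n\log n)^{1/4}\sqrt{pn}<\frac{pn}{M^5}.
\]
The second inequality follows from the lower bound on $p$. Assume that this event
holds, and let $|A|\ge\frac{r_k(M)+2}Mn$. The hypothesis on $p$ forces $n\ge M^2$,
so Lemma \ref{lem:var} gives
\[
 \sum_{s\in S}\Lambda_s(A)\ge p\sum_{s\in[n]}\Lambda_s(A)-Z>0 .
\]
Thus $S$ meets $D_k(A)$.

For the last assertion, choose $M\ge k$ with $(r_k(M)+2)/M\le\delta$ and identify
$\Z_n$ with $[n]$. A $k$-term progression of integers in $[n]$ with difference in
$S$ is an edge of $H_k(n,p)$.
\end{proof}

\subsection{Recurrence and convergence along random sequences}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
For (i), fix $k\ge3$ and a rational $\delta>0$. Let $\mathcal E_n$ be the event
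that $R$ meets $D_k(A)$ for every $A\subseteq[n]$ with $|A|\ge\delta n$. Each
$s\le n$ lies in $R$ with probability at least $\sigma_n$. By Theorem
\ref{thm:ind} and monotonicity, $\PP(\mathcal E_n)\to1$. So almost surely, for each
of the countably many pairs $(k,\delta)$, some $\mathcal E_n$ holds. A set of upper
density greater than $\delta$ has, for every $n$, at least $\delta n$ elements in
some interval of length $n$. This proves (i).

For (ii), it suffices to treat a fixed $\ell$. Put $k=\ell+1$, $\xi_s=1_{s\in R}$
and $W_n=\sum_{s\le n}\sigma_s$, so that $W_n\sim n^{1-a}/(1-a)$. Let
\[
 Z_n=\max_{f\in\BB(k,kn)}\Big|\sum_{s\le n}(\xi_s-\sigma_s)\Lambda_s(f)\Big|,
\]
where $\Lambda_s$ is now normalized by $1/(kn)$. Since $a<1/2$, Lemma
\ref{lem:unif} gives $\E Z_n/W_n=O(n^{-c})$ for some $c>0$. Take $n_i=i^B$ for an
integer $B>1/c$. Then $\sum_i\E Z_{n_i}/W_{n_i}<\infty$. Combining this with the
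strong law of large numbers, we have almost surely
\begin{equation}\label{eq:as}
 Z_{n_i}/W_{n_i}\to0\qquad\text{and}\qquad|R\cap[n]|/W_n\to1 .
\end{equation}
These events make no reference to any system. Fix $R$ satisfying \eqref{eq:as}.

Now take a system $(X,\mu,T)$ and functions with $|g_j|\le1$ everywhere. Write
\[
 F_s=\prod_{j=1}^\ell g_j\circ T^{js},\qquad
 E_n=\sum_{s\le n}(\xi_s-\sigma_s)F_s .
\]
Given $x\in X$, put $f_j(y)=g_j(T^yx)$ for $1\le j\le\ell$ and $y\in[kn]$. Let $f_0$
be supported on $[n]$, with $|f_0(y)|=1$ and $f_0(y)E_n(T^yx)=|E_n(T^yx)|$ there.
Then
\[
 \frac1n\sum_{y=1}^n|E_n(T^yx)|
 =k\sum_{s\le n}(\xi_s-\sigma_s)\Lambda_s(f)\le kZ_n .
\]
Integrating over $x$ gives $\|E_n\|_1\le kZ_n$.

By \cite{HK}, the averages $\frac1n\sum_{s\le n}F_s$ converge in $L^2$ to a limit
$F$. The weights $\sigma_s$ decrease and have infinite sum, so partial summation
shows that $W_n^{-1}\sum_{s\le n}\sigma_sF_s\to F$ as well. By \eqref{eq:as}, it
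follows that $W_n^{-1}\sum_{s\le n}\xi_sF_s\to F$ in $L^1$ along the sequence
$n_i$. Since $|F_s|\le1$, $W_{n_{i+1}}/W_{n_i}\to1$ and $|R\cap[n]|\sim W_n$, the
averages of $F_s$ over $R\cap[n]$ converge to $F$ in $L^1$ along all $n$. They are
uniformly bounded, so they also converge in $L^2$.
\end{proof}

\section{A lower bound for long progressions}\label{sec:sharp}

The example is a version of the Reed--Muller code. The leading part of a
polynomial can be recovered from its values along any long enough progression.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Fix $d\ge1$ and let $r\ge2$. Put
\[
 k=dr+1,\qquad b=2kr,\qquad n=b^{d+1},
\]
and define $\iota:\Z^{d+1}\to\Z$ by $\iota(x_0,\dots,x_d)=\sum_ix_ib^i$. Let $U$ be
the set of vectors $(1,\mathbf y)$ with $\mathbf y\in\{0,\dots,r-1\}^d$, and let
$S=\iota(U)$. Then $|S|=r^d$.

Let signs $(\eps_s)_{s\in S}$ be given. Interpolating on the grid
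$\{0,\dots,r-1\}^d$ and homogenizing, we obtain a real homogeneous polynomial $P$
of degree $k-1$ in $d+1$ variables such that
$\exp(2\pi iP(\mathbf s))=\eps_{\iota(\mathbf s)}$ for every $\mathbf s\in U$. The
coefficient of $t^{k-1}$ in $P(\mathbf x+t\mathbf s)$ is $P(\mathbf s)$. Taking
finite differences gives
\[
 \sum_{j=0}^{k-1}c_jP(\mathbf x+j\mathbf s)=P(\mathbf s),
 \qquad\text{where }c_j=\frac{(-1)^{k-1-j}}{j!\,(k-1-j)!}.
\]
Define $f_j(1+\iota(\mathbf x))=\exp(2\pi ic_jP(\mathbf x))$ for
$\mathbf x\in\{0,\dots,b-1\}^{d+1}$, except that $f_0$ is set to zero unless all
coordinates of $\mathbf x$ are less than $b/2$. For such $\mathbf x$, for
$\mathbf s\in U$ and for $0\le j<k$, the coordinates of $\mathbf x+j\mathbf s$ are
less than $b$. Therefore $\Lambda_s(f)=2^{-d-1}\eps_s$ for every $s\in S$.

The assumed inequality, with all $a_s=1$, now gives
$2^{-d-1}r^{d/2}\le Ck^Bn^\theta$. As $r\to\infty$ with $d$ fixed, we have
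$k=\Theta(r)$ and $n=\Theta(r^{2d+2})$. Hence $d/2\le B+(2d+2)\theta$. Letting
$d\to\infty$ gives $\theta\ge1/4$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

\begin{itemize}
\item Conjecture \ref{conj:flw} remains open, and so does Alon's conjecture on
random Cayley graphs. For $k=2$ and $k=3$, our bounds are weaker than the known
ones, and for $k=4$ they have the same exponent. By Proposition \ref{prop:sharp},
an improvement of the exponent in Theorem \ref{thm:key} that holds for all $k$
must have a constant growing faster than any power of $k$. This does not rule out
such an improvement. We expect that for fixed $k$ the factor $(n\log n)^{1/4}$ can
be replaced by $n^{o(1)}$.

\item Theorem \ref{thm:key} gives a lower bound for a class of locally decodable
codes. Suppose that $m$ message bits are encoded by $n$ signs. Suppose also that
the $i$th bit can be recovered, with constant advantage, as the product of the
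signs along a random $k$-term progression with difference $s_i$, where the $s_i$
are distinct. Then $n=\Omega(k^{-6}m^2/\log m)$, with the implied constant
depending only on the advantage. The proof uses the arithmetic structure of the
queries through Lemma \ref{lem:order}, and gives no new bound for general codes.

\item The results apply to every pattern $x+c_1s,\dots,x+c_\ell s$ with fixed
distinct integers $c_i$, since such a pattern is contained in a longer
progression. For polynomial progressions, and for corners in $[n]^2$, we do not
know an ordering that does the work of Lemma \ref{lem:order}. It would be
interesting to obtain an exponent independent of the length for
$x,x+s,x+s^2,\dots,x+s^\ell$.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{A13} N. Alon, The chromatic number of random Cayley graphs,
\emph{European J. Combin.} 34 (2013), 1232--1243.

\bibitem{ABCH} N. Alon, S. Ben-David, N. Cesa-Bianchi and D. Haussler,
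Scale-sensitive dimensions, uniform convergence, and learnability,
\emph{J. ACM} 44 (1997), 615--631.

\bibitem{AP} N. Alon and H. T. Pham, Random Cayley graphs and random sumsets,
arXiv:2509.02561.

\bibitem{AGKM} O. Alrabiah, V. Guruswami, P. K. Kothari and P. Manohar, A
near-cubic lower bound for 3-query locally decodable codes from semirandom CSP
refutation, \emph{Proc. STOC} (2023), 1438--1448.

\bibitem{BHKL} A. Basu, J.-T. Hsieh, P. K. Kothari and A. D. Lin, Improved lower
bounds for all odd-query locally decodable codes, \emph{Proc. FOCS} (2025).

\bibitem{BC} J. Bri\"et and D. Castro-Silva, On the threshold for Szemer\'edi's
theorem with random differences, \emph{Electron. J. Combin.} 31 (2024).

\bibitem{BDG} J. Bri\"et, Z. Dvir and S. Gopi, Outlaw distributions and locally
decodable codes, \emph{Theory Comput.} 15 (2019).

\bibitem{BG} J. Bri\"et and S. Gopi, Gaussian width bounds with applications to
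arithmetic progressions in random settings, \emph{Int. Math. Res. Not.} (2020),
8673--8696.

\bibitem{CL} J. Chae and H. Lee, Random Cayley sum hypergraphs and $k$-fold
sumsets, arXiv:2610.08629.

\bibitem{Chr} M. Christ, On random multilinear operator inequalities,
arXiv:1108.5655.

\bibitem{CT} T. M. Cover and J. A. Thomas, \emph{Elements of Information Theory},
2nd ed., Wiley, 2006.

\bibitem{FLW12} N. Frantzikinakis, E. Lesigne and M. Wierdl, Random sequences and
pointwise convergence of multiple ergodic averages, \emph{Indiana Univ. Math. J.}
61 (2012), 585--617.

\bibitem{FLW16} N. Frantzikinakis, E. Lesigne and M. Wierdl, Random differences in
Szemer\'edi's theorem and related results, \emph{J. Anal. Math.} 130 (2016),
91--133.

\bibitem{HK} B. Host and B. Kra, Nonconventional ergodic averages and
nilmanifolds, \emph{Ann. of Math.} 161 (2005), 397--488.

\bibitem{JM} O. Janzer and P. Manohar, A $k^{q/(q-2)}$ lower bound for odd query
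locally decodable codes from bipartite Kikuchi graphs, \emph{Proc. FOCS} (2025).

\bibitem{KT} J. Katz and L. Trevisan, On the efficiency of local decoding
procedures for error-correcting codes, \emph{Proc. STOC} (2000), 80--86.

\bibitem{KdW} I. Kerenidis and R. de Wolf, Exponential lower bound for 2-query
locally decodable codes via a quantum argument, \emph{J. Comput. System Sci.} 69
(2004), 395--420.

\bibitem{KRU} S. Kudekar, T. Richardson and R. Urbanke, Threshold saturation via
spatial coupling: why convolutional LDPC ensembles perform so well over the BEC,
\emph{IEEE Trans. Inform. Theory} 57 (2011), 803--834.

\bibitem{PP} S. Peluse and S. Prendiville, Quantitative bounds in the nonlinear
Roth theorem, \emph{Invent. Math.} 238 (2024), 865--903.

\bibitem{Sz} E. Szemer\'edi, On sets of integers containing no $k$ elements in
arithmetic progression, \emph{Acta Arith.} 27 (1975), 199--245.

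\bibitem{V} P. Varnavides, On certain sets of positive density, \emph{J. London
Math. Soc.} 34 (1959), 358--360.

\end{thebibliography}
\end{document}
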